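\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\ms}[1]{{\mathsf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The $(\log t)^{1/2}$ law for lattice gases]
{The $(\log t)^{1/2}$ law for two dimensional lattice gas models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Landim, Ram\'{\i}rez and Yau showed that the viscosity of a half filled
planar lattice gas grows at least like $\log\log t$, in the sense of
Laplace transforms, and conjectured the rate $(\log t)^{1/2}$. We prove
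that the Green-Kubo matrix is asymptotic to $D_*(\log t)^{1/2}$ as
$t\to\infty$, where $D_*$ is given by an explicit finite dimensional
equation. This holds at half filling for every nondegenerate set of
velocities. For symmetric sets it also holds in the presence of sound
waves: for almost every density and mean velocity, and for the fluid at
rest at all densities but two. At these two densities the law is false.
\end{abstract}

\subjclass[2020]{primary 60K35}
\keywords{Lattice gas, Green-Kubo formula, superdiffusivity, mode coupling}

\maketitle

\section{Introduction}

The transport coefficients of a fluid are time integrals of equilibrium
current correlations. Since the work of Alder and Wainwright \cite{AW}
these integrals have been expected to diverge in the plane.
Self-consistent and renormalization group arguments \cite{WAG,FNS} predict
that the viscosity measured at time $t$ is of order $(\log t)^{1/2}$; see
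also \cite{An}.

For the stochastic lattice gases of Esposito, Marra and Yau \cite{EMY},
which conserve mass and momentum, the viscosity is finite in dimension
three. In dimension two, Landim, Ram\'{\i}rez and Yau \cite{LRY} used the
resolvent method of \cite{LQSY} to prove a lower bound $\log\log t$, in the
sense of Laplace transforms. They worked at zero chemical potential, where
the speed of sound vanishes, and gave a heuristic derivation of the
exponent $1/2$.

Much more is known for related models. Yau \cite{Y} obtained the
$(\log t)^{2/3}$ law for asymmetric exclusion up to lower order factors.
The exact asymptotics in that class are due to Cannizzaro, Moulard and
Toninelli \cite{CMT} for the stochastic Burgers equation, and to Moulard
\cite{M} for exclusion. The exponent $1/2$ was established, up to lower
order factors, for the anisotropic KPZ equation \cite{CET} and for a
diffusion in the curl of the free field \cite{CHT}. For the latter these
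factors were removed in \cite{CMOW} and the constant was found in
\cite{ABK}. None of these models has sound waves.

In this paper we prove the conjecture of \cite{LRY} with its constant,
pointwise in time, and we extend it to almost all equilibrium states. We
also show that it does not extend to all of them.

We solve the resolvent equation approximately by a recursion in the degree,
an idea taken from \cite{CGT,CMT}. In the $2/3$ class the recursion is
contracting. Here it is not, because its leading part
$D\mapsto\int 1/D$ turns an error by a factor $K$ into an error by a factor
$1/K$. To restore contraction we remove, at each step, a small fraction of
the current and treat it by a fluctuation-dissipation equation in the sense
of Landim and Yau \cite{LY}. The viscosity produced by this equation is
unknown, but it is the same at even and at odd steps and it is essentially
nonnegative. These two facts and a rough upper bound suffice. The
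quantitative fluctuation-dissipation equation is proved by hole filling
\cite{W} in momentum space. Correctors from one scale are similarly reused
at larger scales in \cite{CMOW,ABK}.

\section{The model}\label{sec2}

Let $E$ be the space of affine functions on $\bb R^2$ and $\mc J$ the space
of polynomials of degree at most two which vanish at the origin. We
identify $k\in\bb R^2$ with the function $v\mapsto k\cdot v$, so that
$kh\in\mc J$ for $h\in E$. Fix a finite set of velocities
$\mc V\subset\bb R^2$ which is nondegenerate in the sense that
\begin{equation}\label{nd}
\text{no nonzero element of $\mc J$ vanishes on $\mc V$.}
\end{equation}
The collision set $\mc Q$ consists of quadruples $q=(v,w,v',w')$ of
distinct velocities with $v+w=v'+w'$, and is invariant under the exchange
of the two pairs. As in \cite{LRY}, mass and momentum are the only
collision invariants: if $h(v)+h(w)=h(v')+h(w')$ for all $q\in\mc Q$, then
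$h$ is affine. An example is any nonzero multiple of $\{-1,0,1\}^2$ with
all possible collisions.

On configurations $\eta\in\{0,1\}^{\bb Z^2\times\mc V}$ the generator is
$\mc L=\mc L^{ex}+\mc L^c$, where
\begin{align*}
\mc L^{ex}f&=\sum_{x,v}\sum_{e=\pm e_1,\pm e_2}
(\gamma+\tfrac12 e\cdot v)\,\eta(x,v)[1-\eta(x+e,v)]\,
[f(\eta^{x,x+e,v})-f(\eta)],\\
\mc L^cf&=\sum_{x,q}\eta(x,v)\eta(x,w)[1-\eta(x,v')][1-\eta(x,w')]\,
[f(\eta^{x,q})-f(\eta)].
\end{align*}
Here $\eta^{x,x+e,v}$ and $\eta^{x,q}$ are the configurations after the
jump and after the collision, and $\gamma>0$ makes all rates nonnegative.

\subsection{The invariant states}
A chemical potential $\bl\in E$ defines an invariant product measure
$\mu_\bl$ with densities $\theta_v=(1+e^{-\bl(v)})^{-1}$. Fix $\bl$, put
$\chi_v=\theta_v(1-\theta_v)$, and give functions on $\mc V$ the scalar
product $(h,h')=\sum_v\chi_vh(v)h'(v)$. Let $\Pi_E$ be the orthogonal
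projection on $E$, and $\mc O$ an orthonormal basis of $E$. The conserved
quantities are $I_h=\sum_vh(v)[\eta(0,v)-\theta_v]$, $h\in E$. Up to a
gradient, the current of $I_h$ in the direction $k$ is
$$
w_{k\otimes h}=\frac12\sum_{i,v}k_iv_ih(v)\,[\eta(0,v)-\eta(e_i,v)]^2 .
$$
The linearized Euler equations are governed by the symmetric operators
$\ms A(k)h=\Pi_E[(1-2\theta)kh]$ on $E$. The part of the current orthogonal
to the conserved quantities is
$$
\sigma_{k\otimes h}=w_{k\otimes h}-E_{\mu_\bl}[w_{k\otimes h}]-I_{\ms A(k)h}.
$$
This defines $\sigma_\zeta$ for $\zeta\in\bb R^2\otimes E$ by linearity.
Objects defined on $\mc J$ are extended to $\bb R^2\otimes E$ through the
map $k\otimes h\mapsto kh$. Taylor's formula gives
$E_{\mu_{\bl+h}}[\sigma_\zeta]=G_\zeta(h,h)+O(|h|^3)$, where for $j\in\mc J$
\begin{equation}\label{G}
G_j(h,h')=\frac12\sum_v\chi_v\Big\{(1-6\chi_v)j-(1-2\theta_v)
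\Pi_E[(1-2\theta)j]\Big\}(v)\,h(v)h'(v).
\end{equation}
We also view $G_j$ as a symmetric operator on $E$.

\subsection{Mode coupling}
Let $k_\varphi=(\cos\varphi,\sin\varphi)$. By Rellich's theorem
\cite[Theorem II.6.1]{K},
$\ms A(k_\varphi)=\sum_b\omega_b(\varphi)\pi_b(\varphi)$, with distinct real
analytic functions $\omega_b$ and real analytic orthogonal projections
$\pi_b$ whose sum is the identity. For $0\le\varphi<\pi$ and
$t\in\bb R\setminus\{0\}$ set $\omega_b(tk_\varphi)=t\omega_b(\varphi)$ and
$\pi_b(tk_\varphi)=\pi_b(\varphi)$. We call the labels $b$ \emph{modes}. Put
$$
\alpha_{ab}=1\ \text{ if $a=b$ and $\omega_a(k)$ is linear in $k$},
\qquad \alpha_{ab}=\tfrac12\ \text{ otherwise}.
$$
Let $X$ be a real bilinear form on $\mc J$, or on $\bb R^2\otimes E$, which
is positive on all nonzero $k\otimes h$. On the range of
$\pi_b=\pi_b(\varphi)$ define operators $\ms N$ and $H_j$ by
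$$
(h,\ms Nh')=X(k_\varphi\otimes h,k_\varphi\otimes h'),\qquad
\ms NH_j+H_j\ms N^T=\pi_bG_j\pi_b,
$$
and set
$$
\Phi_b(X)(j,j')=\frac1{\pi^2}\int_0^\pi\tr[G_jH_{j'}]\,d\varphi .
$$
The mode coupling equation, for forms $X_a$ on $\mc J$, and the resulting
constant are
\begin{equation}\label{MC}
X_a=2\sum_b\sqrt{\alpha_{ab}}\;\Phi_b(X_b),\qquad
D_*=\sqrt2\sum_b\Phi_b(X_b).
\end{equation}
They involve neither $\gamma$ nor $\mc Q$. For $\bl=0$ there is a single
mode, and \eqref{MC} reduces to $D_*=\Phi(D_*)$.

Call $\bl$ \emph{regular} if $\bl=0$, or if there are three modes, with
analytic unit eigenvectors $h_b(\varphi)$, such that
\begin{itemize}
\item[(R1)] for each $j\ne0$ there are $b,\varphi$ with
$G_j(h_b(\varphi),h_b(\varphi))\neq0$;
\item[(R2)] for each $b$ there are $\varphi,\varphi'$ with
$G_{k_\varphi h_b(\varphi)}(h_b(\varphi'),h_b(\varphi'))\ne0$.
\end{itemize}

\subsection{Green-Kubo formula}
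Let $\ll f,f'\gg=\sum_x\mathrm{Cov}_{\mu_\bl}(f,\tau_xf')$, where $\tau_x$
is the shift, and
$$
D_\zeta(t)=\gamma|\zeta|^2+\frac1t\int_0^tds\int_0^sdr
\ll\sigma_\zeta,e^{r\mc L}\sigma_\zeta\gg .
$$
For $\bl=0$ and $\zeta=\theta\otimes(r_0+r_1v_1+r_2v_2)$ this is the
quantity $D_{\theta,r}(t)$ of \cite{LRY}, multiplied by the susceptibility,
which is assumed there to be a scalar.

\begin{theorem}\label{main}
Let $\bl$ be regular. Then \eqref{MC} has a solution in symmetric positive
definite forms. For any such solution $D_*$ is positive definite on
$\mc J$, and for every $\zeta\in\bb R^2\otimes E$,
$$
\lim_{t\to\infty}\frac{D_\zeta(t)}{\sqrt{\log t}}=D_*(\zeta,\zeta).
$$
In particular the limit is positive if $\zeta=k\otimes h\neq0$.
\end{theorem}

Write $\mc R_\zeta(\lambda)=\ll\sigma_\zeta,(\lambda-\mc L)^{-1}\sigma_\zeta\gg$.

\begin{theorem}\label{range}
Suppose that $\mc V=-\mc V$.
\begin{itemize}
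\item[(a)] Every $\bl$ outside the zero set of a nonzero real analytic
function is regular.
\item[(b)] A constant $\bl$, that is, a fluid at rest, is regular unless
$\chi_v=1/6$.
\item[(c)] Let $\bl$ be constant with $\chi_v=1/6$, and let
$\zeta=k\otimes h\ne0$ with $h$ linear. As $\lambda\to0$,
\begin{align*}
\mc R_\zeta(\lambda)&\le C(\log\log\lambda^{-1})^{4/3}
&&\text{if }(k,h)=0,\\
\mc R_\zeta(\lambda)&\ge c\,(\log\log\lambda^{-1})^{-4/3}\log\lambda^{-1}
&&\text{if }(k,h)\ne0 .
\end{align*}
\end{itemize}
\end{theorem}

We do not classify the exceptional states of a moving fluid. Some
hypothesis such as \eqref{nd} is needed for any divergence statement about
all components: for $\mc V=\{\pm e_1,\pm e_2\}$ one has
$\sigma_{e_1\otimes v_2}=0$.

Equation \eqref{MC} is solved, and Theorem \ref{range} is proved, in
Section \ref{sec8}. The rest of Theorem \ref{main} is a consequence of the
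following resolvent estimate.

\begin{lemma}\label{res}
If $\bl$ is regular then, as $\lambda\to0$,
$$
\mc R_\zeta(\lambda)=\sqrt{\log\lambda^{-1}}\,
\Big\{D_*(\zeta,\zeta)+O\big((\log\log\lambda^{-1})^{-1/8}\big)\Big\}.
$$
\end{lemma}

Indeed, $\ll\sigma_\zeta,e^{|t|\mc L}\sigma_\zeta\gg$ is a positive
definite function of $t$, hence the Fourier transform of a finite symmetric
measure $\mf m$. Let $\mf m_t$ be the image of $t(\log t)^{-1/2}\mf m$ under
$x\mapsto tx$. The lemma, with $\lambda=a/t$, says that
$\int a(a^2+x^2)^{-1}\mf m_t(dx)\to D_*(\zeta,\zeta)$ for every $a>0$. The
functions $(1+x^2)/(a^2+x^2)$ span a dense subspace of the even continuous
functions on $[-\infty,\infty]$. So $\mf m_t(dx)/(1+x^2)$ converges weakly
to $D_*(\zeta,\zeta)\,dx/[\pi(1+x^2)]$, and
$$
\frac{D_\zeta(t)-\gamma|\zeta|^2}{\sqrt{\log t}}
=\int\frac{1-\cos x}{x^2}\,\mf m_t(dx)\longrightarrow D_*(\zeta,\zeta).
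$$

From now on $\lambda$ is small, $|\zeta|=1$, and
$$
\ell=\tfrac12\log\lambda^{-1},\quad g=(\log\ell)^{5/4},\quad
\varepsilon=e^{-g},\quad \Theta=(\log\ell)^{2/3},\quad K=(\log\ell)^{3/4}.
$$
Thus $g\log g\le\Theta^2\le K\sqrt g$. Constants $c,C>0$ do not depend on
$\lambda$. A quantity is \emph{negligible} if it is $O(\varepsilon^c)$.
This property survives multiplication by $\ell^C$.

\section{Dual representation}\label{sec3}

Let $\xi_{x,v}=(\eta(x,v)-\theta_v)/\sqrt{\chi_v}$. Let $\mf F$ be the
symmetric Fock space over $\ell^2(\bb Z^2\times\mc V)$, with annihilation
operators $a_{x,v}$. The orthonormal products $\xi_B$ identify
$L^2(\mu_\bl)$ with the subspace on which no point $(x,v)$ is occupied
twice. We call its elements \emph{physical} and denote the projection on it
by $\Pi$. From now on ``particle'' refers to this Fock space, and the number
of particles is the \emph{degree}. If $f$ is a multilinear polynomial in
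$\xi$, then $f(a)$ is obtained by replacing $\xi$ by $a$. We embed $E$
isometrically in the space $\bb R^{\mc V}$ of states of a particle by
$h\mapsto(\sqrt{\chi_v}h(v))_v$. States orthogonal to $E$ are \emph{fast}.

Let $\mf F_k$ be the space of kernels of degree at least one which are
multiplied by $e^{ik\cdot z}$ when all points are shifted by $z$, the norm
being computed by summing over translation classes. In Fourier variables
these are functions of a list $\bk=(k_1,\dots,k_n)$ of momenta on the torus
with sum $k$. A centered local function $f$ is identified with
$\sum_xe^{ik\cdot x}\tau_xf\in\mf F_k$, and $\ll\cdot,\cdot\gg$ is the
scalar product of $\mf F_0$. All these scalar products are now written
$\ip\cdot\cdot$, antilinear on the left.

A polynomial $T$ in the annihilators, without constant term, maps $\mf F_k$
to $\mf F$. Its adjoint $T^*$ creates the same particles and sums over
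translations. To the list of momenta of $Tu$ we add a \emph{marked point},
whose momentum $k_0$ is the total annihilated momentum. Thus the first
annihilator leaves the list unchanged, and each further one merges a
particle with the marked point.

\subsection{The generator}
For $i=1,2$ and $v\in\mc V$ put
$$
\ms d=a_{e_i,v}-a_{0,v},\qquad \ms s=a_{e_i,v}+a_{0,v},\qquad
\ms c=a_{e_i,v}a_{0,v}.
$$
In each term below, $\ms Z$ is the projection of $\mf F$ on the vectors for
which the two, or four, points involved in that term are empty. On physical
vectors,
\begin{equation}\label{gen}
\mc L=\sum_{i,v}\Big\{-\gamma\,\ms d^*\ms Z\ms d
+\tfrac12v_i(1-2\theta_v)\,\ms s^*\ms Z\ms d
+v_i\sqrt{\chi_v}\,(\ms d^*\ms Z\ms c-\ms c^*\ms Z\ms d)\Big\}
-\sum_q\ms r_q^*\ms Z\ms r_q .
\end{equation}
To see this, drop the index $v$. The bond $(0,e_i)$ contributes
$[\gamma+\frac12v_i(\eta_0-\eta_{e_i})](\xi_0-\xi_{e_i})\ms Z\ms df$ to
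$\mc Lf$, and
$$
(\eta_0-\eta_{e_i})(\xi_0-\xi_{e_i})
=2\sqrt\chi+(1-2\theta)(\xi_0+\xi_{e_i})-2\sqrt\chi\,\xi_0\xi_{e_i}.
$$
For the constant term use that the sum of $\ms df$ over all parallel bonds
vanishes, and that
\begin{equation}\label{Zd}
(1-\ms Z)\ms df=(\xi_0-\xi_{e_i})\,\ms cf .
\end{equation}
The collisions are reversible. The difference of the values of $f$ before
and after the collision $q$ at the origin is a multiple of
$\ms Z\ms r_qf$, where $\ms r_q=\sum_{n=1}^4\ms r_q^{(n)}$ is a multilinear
polynomial in the four annihilators and $\ms r_q^{(n)}$ has degree $n$. This
gives the last sum. By the assumption on $\mc Q$, the common kernel of the
linear forms $\ms r_q^{(1)}$ is $E$.

For each operator $T$ in \eqref{gen} we have $\ms ZT\Pi=\Pi\ms ZT$. Hence
\eqref{gen} computes $\ip{\Pi F'}{\mc L\Pi F}$ as soon as one of $F,F'$ is
physical. The adjoint $\mc L^*$ is obtained by changing the sign of the
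factors $v_i$, or by the reflection $x\mapsto-x$. If $\ms Z$ is omitted,
the first sum becomes $\gamma\Delta+A_0+A_-+A_+$, in this order.

The vectors $z=(E_{\mu_{\bl'}}[\xi_{0,v}])_v$, $\bl'\in E$, form a surface
which near $0$ is a graph $z=h+\Gamma(h,h)+O(|h|^3)$, with $h\in E$ and
$\Gamma(h,h)\perp E$. On it $\ms r_q(z)=0$, because the density
$\prod_v(1+z_v\xi_{0,v})$ is invariant under collisions. Therefore, on
$E\times E$ and at zero momentum,
\begin{equation}\label{Gam}
\ms r_q^{(2)}+\ms r_q^{(1)}\Gamma=0,\qquad
\sigma_\zeta^{(2)}+\sigma_\zeta^{(1)}\Gamma=G_\zeta .
\end{equation}

\subsection{Norms}
Let $\nabla u$ be the collection of all $\sqrt\gamma\,\ms Z\ms du$ and
$\ms Z\ms r_qu$. For physical $u$ and arbitrary $F$ set
$$
\|u\|_{1,\nu}^2=\nu\|u\|^2+\|\nabla u\|^2,\qquad\|u\|_1=\|u\|_{1,\lambda},
\qquad |F|_1^2=\ip F{(\lambda-\Delta)F}.
$$
Dual norms carry the index $-1$. The symbol of $-\Delta$ is comparable to
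$|\bk|^2=\sum|k_i|^2$. Local functions are a core for $\mc L^*$, and $\mc L$
is bounded in each degree. Thus $u=(\lambda-\mc L^*)^{-1}\sigma_\zeta$
satisfies, for physical $f\in\mf F_0$ of bounded degree,
\begin{equation}\label{dual}
\|u\|_1^2\le\ip u{\sigma_\zeta}=\mc R_\zeta(\lambda),\qquad
\ip u{(\lambda-\mc L)f}=\ip{\sigma_\zeta}f .
\end{equation}
Only components of degree at most $\ell$ will ever be tested, and the left
hand sides of all bounds below refer to these components.

Let $\one_\delta$ be the projection on lists whose momenta are all at most
$\delta$. By the Schwarz inequality, as operators on $\mf F$,
\begin{equation}\label{PS}
\|a_{x,v}\one_\delta\|+\|(1-\ms Z)\one_\delta\|\le C\sqrt\ell\,\delta .
\end{equation}
When a pair $k_1,k_2$ is annihilated or created, $M$ denotes the largest
modulus in the merged list $(k_0,k_3,\dots,k_n)$, where $k_0=k_1+k_2$.

\begin{lemma}\label{pair}
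Let $T$ annihilate a pair with a bounded symbol $t(\bk)$. Suppose that
$\int_{|k_1|>3M}|t|^2(\lambda+|k_1|^2)^{-1}dk_1\le\mc A$ for every merged
list. Then $\|TF\|^2\le C(\mc A+n\log n)|F|_1^2$ for $F$ of degree $n$.
One can always take $\mc A=C\log\lambda^{-1}$.
\end{lemma}

\begin{proof}
$\|TF\|^2$ is $n(n-1)$ times the integral of $|\int tF\,dk_1|^2$. On
$|k_1|>3M$ use the Schwarz inequality with the weight $\lambda+|k_1|^2$.
There $k_1,k_2$ are the two largest momenta, so at most two of the $n(n-1)$
ordered pairs contribute. On $|k_1|\le3M$ use the weight
$|k_1|^{2-2\delta}$. Summing over ordered pairs gives the multiplier
$C\delta^{-1}n|\bk|^{2\delta}\sum_i|k_i|^{2-2\delta}
\le C\delta^{-1}n^{1+\delta}|\bk|^2$. Take $\delta=1/\log(n+1)$.
\end{proof}

A \emph{contact operator} is a product of two, three or four annihilators
at sites within distance one of the origin. For physical $u$ and $T$ in
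\eqref{gen}, $\|(1-\ms Z)Tu\|$ is bounded by a sum of norms of contact
operators applied to $u$. Let $u^{\rm f}$ be the part of $u$ with at least
one fast particle.

Fix a smooth bump function supported in $1\le|z|\le2$, and let $\ms m_r$ be
the probability on $\bb Z^2$ proportional to its dilation by $r$. We use
the standard bound on effective resistance: for $y\neq y'$ near the origin
and large $r$, there is a flow $\ms f$ from $\delta_y$ to $\ms m_r$ which
avoids $y'$, lives in the ball of radius $3r$, and satisfies
$\sum_b\ms f(b)^2\le C\log r$.

\begin{lemma}\label{contact}
Let $u\in\mf F_k$ be physical and let $T$ be a contact operator.
\begin{itemize}
\item[(a)] $\|Tu\|+|u|_1+\|u^{\rm f}\|\le\ell^C\|u\|_1$.
\item[(b)] For $\delta\le\ell^{-2}$, $|\one_\delta u|_1\le C\|u\|_1$. Hence
$\|\Pi F\|_{-1}\le C|F|_{-1}$ if $F=\one_\delta F$.
\item[(c)] If $u$ has degree at most $n\le\ell$ and
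$\lambda\le\nu\le1/2$, then
$$\|Tu\|^2\le C(\log\nu^{-1}+n\log\ell)\|u\|_{1,\nu}^2 .$$
\end{itemize}
\end{lemma}

\begin{proof}
Annihilators are contractions on physical vectors of $\mf F$, so it is
enough to consider pairs. As in \cite{LQSY,LRY} we pass to the pair density.
Let $u$ have degree $n$ and put $\rho(z)=\|a_{0,v}a_{z,v'}u\|$, omitting
$z=0$ if $v=v'$. For neighbors $z,z'$, the states in which both $(z,v')$ and
$(z',v')$ are occupied contribute equally to $\rho(z)^2$ and $\rho(z')^2$.
So $|\rho(z)-\rho(z')|\le\|a_{0,v}\ms Z(a_{z',v'}-a_{z,v'})u\|$, and the sum
of the squares over all bonds is at most $Cn\sum_{i,v}\|\ms Z\ms du\|^2$.
Summation along the flow gives
\begin{equation}\label{HO}
\rho(y)^2\le Cn\log r\sum_{i,v}\|\ms Z\ms du\|^2
+2\sum_z\ms m_r(z)\|a_{0,v}a_{z,v'}u\|^2 .
\end{equation}
The last sum is at most $Cn^2r^{-2}\|u\|^2$. Taking $r=\lambda^{-1/2}$ and
summing over degrees, we get $\|Tu\|\le C\ell\|u\|_1$. Now $\ms du$ and
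$\ms r_q^{(1)}u$ differ from multiples of components of $\nabla u$ by
contact terms, and the $\ms r_q^{(1)}$ span the fast annihilators. This
proves (a). Part (b) follows from \eqref{Zd}, \eqref{PS} and
$\|\ms cu\|\le C\ell\|u\|_1$.

For (c), split $u=u'+u''$ in the last sum of \eqref{HO}, with
$u'=\one_{\ell^{-2}}u$. By (a), $\|u''\|\le\ell^C\|u\|_1$, so $u''$
contributes at most $\|u\|_1^2$ if $r$ is a large power of $\ell$. To $u'$
apply Lemma \ref{pair}, with $\nu$ in place of $\lambda$, and then (b).
\end{proof}

\section{Removal of hard core and collisions}\label{sec4}

A vector is \emph{soft} if it is fixed by $\one_{2\varepsilon}$. It is
\emph{slow} if moreover its degree is at most $g$ and all its particles are
in states of $E$. We write a pair with small momenta as $k_0/2\pm p$ and
call $s(p)=\log|p|^{-1}$ its \emph{scale}. Let
$$
G_\zeta[1]=\sum_{h,h'\in\mc O}G_\zeta(h,h')I_h(a)I_{h'}(a),
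$$
and let $G_\zeta[t]$ be the same operator with an additional symbol $t$.
For an interval $J$, let $Q_J^\zeta\in\mf F_k$ be the vector of degree two
obtained by applying $G_\zeta[\one\{s(p)\in J\}]^*$ to the vacuum. The next
lemma is a second order Boltzmann-Gibbs principle, in the terminology of
\cite{GJ}.

\begin{lemma}\label{BG}
For physical $u\in\mf F_0$, in degrees at most $g$,
$$
\big\|\one_{2\varepsilon}\big(\sigma_\zeta(a)
-G_\zeta[\one\{|p|\le\varepsilon\}]\big)u\big\|\le C\Theta\|u\|_1 .
$$
In particular $\|\sigma_\zeta-\Pi Q^\zeta_{[g,\infty)}\|_{-1}\le C\Theta$.
\end{lemma}

\begin{proof}
Let $\|u\|_1=1$ and call a polynomial $f$ harmless if
$\|\one_{2\varepsilon}f(a)u\|\le C\Theta$. By \eqref{PS} and Lemma
\ref{contact}(a), inserting $\ms Z$ causes a negligible error. So
$\xi_{e_i,v}-\xi_{0,v}$ and $\ms r_q(\xi_0)$ are harmless. They have mean
zero under every $\mu_{\bl'}$. Subtracting a combination of them from
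$\sigma_\zeta$ removes its linear part. What remains has monomials of degree
two to four, in which no velocity occurs more than twice. Its quadratic
part, at zero momentum and on $E\times E$, is $G_\zeta$.

Write a monomial as $\xi_B\xi_{y,v}$. Let $r$ be a large power of $\ell$ and
$\bar\xi_v=\sum_z\ms m_r(z)\xi_{z,v}$. We claim that
$\xi_B(\bar\xi_v-\xi_{y,v})$ is harmless. The corresponding operator is
$\sum_b\ms f(b)a_B\ms d_b$, where $\ms d_b$ is the translate of $\ms d$ to
the bond $b$ and the flow avoids the point of $B$ with velocity $v$, if
there is one. Insert $\ms Z$ in each term and translate $b$ back to the
origin, which on soft vectors costs a phase $1+O(r\varepsilon)$. Up to
negligible errors we obtain, for each of the two directions of bonds,
$$
\one_{2\varepsilon}f(a)\,\ms Z\ms du,\qquad f=\sum_b\ms f(b)\xi_{B-b},
\qquad\|f\|^2\le C\log r .
$$
Put the product $f(a)f(a)^*$ on $\mf F$ in normal order. The constant term
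is $\|f\|^2$. Each of the other $O(r^C)$ terms contains an annihilator and
is negligible on soft vectors, by \eqref{PS}. Hence
$\|\one_{2\varepsilon}f(a)\|\le\|f\|+1$, which proves the claim.

It remains to consider $\xi_B\bar\xi_v$. If $|B|\ge2$ it is harmless, since
$\|\bar\xi_v(a)\|\le C\sqrt\ell/r$ and $\|a_Bu\|\le\ell^C$. The terms with
$|B|=1$ annihilate a pair with a bounded symbol whose Lipschitz constant is
$O(r)$. When the merged list is soft and $|k_1|>r^{-1/2}$, this symbol is
$O(1/r)$, and the contribution is $O(\ell^C/r)$. On $|k_1|\le r^{-1/2}$ the
contribution of $u^{\rm f}$ is $O(\ell^Cr^{-1/2})$ by the Schwarz
inequality. On the rest, the symmetrized symbol minus
$G_\zeta\one\{|p|\le\varepsilon\}$ is bounded, and it is $O(r\varepsilon)$
for $|p|\le\varepsilon$. Lemma \ref{pair} with $\mc A=Cg$ and Lemma
\ref{contact}(b) give the bound $C(g\log g)^{1/2}\le C\Theta$. The last
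assertion of the lemma is the vacuum component of the first.
\end{proof}

Let $\Gamma$ also denote the operator which annihilates two particles at
one site and creates there the fast particle $\Gamma(\cdot,\cdot)$. Let
$\partial_{i,h}$ be $I_h(a)$ multiplied by $\sqrt{-1}\,k_0\cdot e_i$. Define
$$
\mc WF=\Pi(F+\Gamma F),\qquad
\ms B=\sum_{i}\sum_{h\in\mc O}
G_{e_i\otimes h}[\one\{M/\varepsilon<|p|\le\varepsilon\}]^*\,\partial_{i,h}.
$$
Thus $\ms B$ splits a particle $(k,h)$ into a pair with amplitude
$iG_{kh}$, and the new pair has much larger momenta than all other
particles. Finally, let $\Omega$ be the sum over all particles of
$\ms A(k_i)$. A particle is in mode $b$ if its state is in the range of
$\pi_b(k_i)$. For given modes, $\Omega$ is the number
$\sum_i\omega_{b_i}(k_i)$.

\begin{lemma}\label{eff}
For slow $F\in\mf F_0$,
\begin{gather*}
\big\|(\lambda-\mc L)\mc WF-\Pi(\lambda-i\Omega-\ms B+\ms B^*)F\big\|_{-1}
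\le C\Theta|F|_1,\\
\ip{\sigma_\zeta}{\mc WF}=G_\zeta[1]F_2+O(\varepsilon^c|F|_1),
\end{gather*}
where $F_2$ is the component of degree two.
\end{lemma}

\begin{proof}
Let $|F|_1=1$ and test against a physical $u$ with $\|u\|_1=1$. By Lemma
\ref{pair}, $\|\Gamma F\|\le\ell^C$. The momenta of $\Gamma F$ are at most
$4\varepsilon$, so $|\Gamma F|_1$ is negligible. We have $\ms r_q^{(1)}F=0$,
and $\ms r_q^{(2)}F+\ms r_q^{(1)}\Gamma F=0$ by \eqref{Gam}. The other terms
of $\ms r_q(F+\Gamma F)$ are negligible by \eqref{PS}. This disposes of the
collisions. The same computation with $\sigma_\zeta$ in place of $\ms r_q$
proves the second formula.

In a term $T'^*\ms ZT$ of the first sum in \eqref{gen}, $T$ is $\ms d$ or
$\ms c$. So $(1-\ms Z)T(F+\Gamma F)$ is negligible, while
$\|(1-\ms Z)T'u\|\le\ell^C$, and we may omit $\ms Z$. The terms
$(\lambda-\gamma\Delta-A_+-A_-)\Gamma F$ are negligible, and $\Delta F$
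contributes $O(1)$ by Lemma \ref{contact}(b).

Expanding the current in the variables $\xi$ shows that
$$
(A_0+A_+)F=\sum_{i}\sum_{h\in\mc O}
\big[I_{\ms A(e_i)h}(a)+\sigma_{e_i\otimes h}(a)\big]^*\,
(e^{ik_0\cdot e_i}-1)I_h(a)F .
$$
The first part is $i\Omega F+O(1)$. By Lemma \ref{BG}, the second is
$\ms BF+O(\Theta)$, except that the restriction $|p|>M/\varepsilon$ is
absent.

The vector $A_-F+A_0\Gamma F$ has negligible norm, so by Lemma
\ref{contact}(a) its fast part can be dropped. The rest merges a pair into a
particle $(k,h)$, $h\in\mc O$, with amplitude
$i(\sigma^{(2)}_{k\otimes h}+\sigma^{(1)}_{k\otimes h}\Gamma)
+O(\varepsilon|k|)$. By \eqref{Gam} this is $-\ms B^*F$ without the
restrictions on $p$, up to a negligible error. In both cases Lemma
\ref{pair}, with $\mc A=Cg$, and Lemma \ref{contact}(b) show that restoring
the restrictions costs $O(\Theta)$.
\end{proof}

\section{Fourier computations}\label{sec5}

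Fix a symmetric positive definite solution $X=(X_a)$ of \eqref{MC}. Let
$-\mc P$ be the derivative at $X$ of the right hand side of the first
equation in \eqref{MC}. It acts on families of bilinear forms on $\mc J$,
not necessarily symmetric. Differentiating the equation for $H_j$ gives
\begin{equation}\label{P}
(\mc PY)_a(j,j')=\frac4{\pi^2}\sum_b\sqrt{\alpha_{ab}}\int_0^\pi
\sum_{h\in\mc O}Y_b(k_\varphi H_jh,\,k_\varphi H_{j'}h)\,d\varphi ,
\end{equation}
where $H_j$ is computed from $X_b$ and $\pi_b$ and extended by zero. By
homogeneity $\mc PX=X$. We prove in Proposition \ref{fixed} that $1+\mc P$
is invertible.

\subsection{The flow of the viscosity}
Put $m(s)=\lfloor s/100\rfloor$ for $s>\sqrt\ell$ and $m(s)=0$ otherwise.
We perform the construction twice. The first time $\beta=0$. The second
time $\beta=(\log\ell)^{-7/8}$, and we are given real bilinear forms $B_m$
on $\bb R^2\otimes E$ such that
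\begin{equation}\label{Bm}
|B_m|\le CK\sqrt m,\qquad B_m(\zeta,\zeta)\ge-m^{0.46}|\zeta|^2 .
\end{equation}
Let $\vartheta(s,s')=1-\beta\one\{s'\le m(s)\}$.

\begin{lemma}\label{flow}
The equation
\begin{equation}\label{floweq}
\ms D_a(s)=\beta B_{m(s)}+\sum_b\int_0^{\alpha_{ab}s}
\vartheta(s,s')\,\Phi_b(\ms D_b(s'))\,ds'
\end{equation}
has a solution on $(0,\ell]$ with $\ms D_a(s)=\sqrt s\,(X_a+O(\beta K))$.
\end{lemma}

\begin{proof}
For $s\le\sqrt\ell$ take $\ms D_a(s)=\sqrt sX_a$, and continue by Picard
iteration as long as $\ms D/\sqrt s$ stays close to $X$. Use the variable
$\log s$ and write $\ms D/\sqrt s=X+Y+Y'$, where $Y'=O(\beta K)$ collects
the terms of \eqref{floweq} with a factor $\beta$. Then $Y$ is continuous,
vanishes initially, and
$$
Y+\mc K*Y=O(\beta K+\sup|Y|^2),\qquad
\mc K_{ab}(t)=-\one\{e^{-t}<\alpha_{ab}\}\,e^{-t/2}\,d\Phi_b(X_b).
$$
The Laplace transform of the kernel is
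$\widehat{\mc K}_{ab}(z)=\alpha_{ab}^z(1+2z)^{-1}\mc P_{ab}$. Consider the
norm $\max_a\sup_{j,j'}|Y_a(j,j')|/\sqrt{X_a(j,j)X_a(j',j')}$. By \eqref{P},
the Schwarz inequality and $\mc PX=X$, we have
$\|\widehat{\mc K}(z)\|\le|1+2z|^{-1}$ for $\Re z\ge0$. Since
$\widehat{\mc K}(0)=\mc P$, the matrix $1+\widehat{\mc K}(z)$ is invertible
on the closed right half plane. Under this condition the Paley-Wiener
theorem \cite[Chapter 2, Theorem 4.1]{GLS} states that an integrable kernel
has an integrable resolvent. So $\sup|Y|\le C(\beta K+\sup|Y|^2)$ on every
interval of existence. Since $\beta K\to0$, the lemma follows by
continuity.
\end{proof}

\subsection{The approximate solution}
Call $p$ \emph{good} if its angle with the horizontal axis is at least
$\varepsilon^{1/10}$ and $|\omega_a(p)-\omega_b(p)|\ge\varepsilon^{1/10}|p|$
for $a\ne b$. By analyticity the other directions have negligible measure.
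A \emph{chain} is a slow vector of $\mf F_0$ supported on states which
contain a pair $k_0/2\pm p$, the \emph{top pair}, such that both its
particles are in the same mode and
$$
M<\varepsilon|p|,\qquad g\le s(p)\le\ell,\qquad p\text{ is good},\qquad
|\Omega|\le|p|^2 .
$$
We define two operators on chains. Let $s$ and $a$ be the scale and the mode
of the top pair.

The operator $\Sigma$ is the sum over the two particles of the top pair of
the operators on the range of $\pi_a(k)$ with matrix elements
$\ms D_a(s)(k\otimes h',k\otimes h)$, where $k$ is the momentum of the
particle. Its norm and its real part are comparable to $\sqrt s\,|p|^2$.

The operator $\ms R$ is the part of $\ms B$ in which a particle of the top
pair splits into a good pair, with equal modes $(b,b)$ and with scale
$s'\in[g,\alpha_{ab}s-2g]$. It maps chains to chains. Indeed, $\Omega$ does
not change if $\alpha_{ab}=1$. Otherwise it changes by $O(e^{-s})$, and
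$e^{-s}\le\varepsilon^4e^{-2s'}$.

The new top pair is the only pair which $\ms B^*$ can merge. Hence, for a
weight $\psi(s,s')=O(\ell)$, the operator $\ms B^*\psi\Sigma^{-1}\ms R$ acts
separately on each particle $(k,h)$ of the top pair. The new pair can be
contracted in two ways, and its momentum is integrated against
$(2\pi)^{-2}dp$. In polar coordinates we find that the matrix element
between $h$, in mode $a$, and any $h'\in E$ is
\begin{equation}\label{loop}
\sum_b\int_{[g,\,\alpha_{ab}s-2g]}\psi(s,s')\,
\Phi_b(\ms D_b(s'))(kh',kh)\,ds'+O(\varepsilon^c|k|^2).
\end{equation}

Fix an interval $J\subset[g,\ell]$. Let $\tilde Q$ be the part of
$Q_J^\zeta\in\mf F_0$ with good $p$ and equal modes. With
$n_0=\lfloor g\rfloor-1$, define
$$
F_2=\Sigma^{-1}\tilde Q,\qquad F_{n+1}=\Sigma^{-1}\vartheta\,\ms RF_n,
\qquad F=\sum_{n=2}^{n_0}F_n .
$$
The factor $\vartheta$ leaves a fraction of the current untreated, and we
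need notation for it. Given $W\in\mf F$ and a family $\rho_k\in\mf F_k$, let
$\rho\star W\in\mf F_0$ be obtained by replacing the marked point of $W$ by
$\rho_{k_0}$. For $W$ of degree $n$,
$$
\rho\star W=\frac1{\sqrt{n!}}\int W(\bk)\,a^*(k_1)\cdots a^*(k_n)\,
\rho_{-k_1-\dots-k_n}\,d\bk ,
$$
with normalized Lebesgue measure and with velocities summed. Let
$W_{m,i,h}$ be the part of $\partial_{i,h}F$ in which the marked point
belongs to the top pair and $m(s)=m$. All its momenta are at most
$2e^{-100m}$. Put
\begin{equation}\label{R}
R^\zeta_{m,k}=Q^\zeta_{[g,m]}-i\sum_{h\in\mc O}B_m(k\otimes h,\zeta)\,h
\in\mf F_k,\qquad
R=\sum_{m>0}\sum_{i,h}R_m^{e_i\otimes h}\star W_{m,i,h},
\end{equation}
where $h$ stands for the vector $I_h$ of degree one. The terms $Q$ in $R$
are the splittings in $\ms BF$ of a particle of the top pair with
$s'\le m(s)$. The other terms act on each particle of the top pair with
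matrix elements $B_{m(s)}(k\otimes h',k\otimes h)$.

\begin{proposition}\label{ansatz}
Let $\psi(s)=\min\{1,(\sqrt\ell/s)^{c_0\beta}\}$, with $c_0>0$ small. Then
\begin{equation}\label{energy}
|F|_1^2\le\frac C{\sqrt g}\int_J\psi(s)\,\frac{ds}{\sqrt s}.
\end{equation}
There is a slow $F'$, with $|F'|_1$ negligible, such that
$$
\big\|(\lambda-\mc L)\mc W(F+F')-\Pi(Q^\zeta_J-\beta R)\big\|_{-1}
\le C\Theta(1+|F|_1).
$$
Each list in the support of $F$ or $F'$ contains a momentum of modulus at
least $\frac12e^{-\sup J}$.
\end{proposition}

\begin{proof}
For a function $f$ of the scale of the top pair let
$\mc E_n(f)=\Re\ip{F_n}{f\Sigma F_n}$. After a splitting, the remaining
particle of the old top pair still records the mode $a$. Therefore
$$
\mc E_{n+1}(f)=\Re\ip{F_n}{\ms B^*\vartheta^2f(s')\Sigma^{-1}\ms RF_n},
$$
which is computed by \eqref{loop}. The following inequalities are between
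quadratic forms, evaluated at unit vectors $k\otimes h$. The forms $\Phi_b$
are nonnegative, and $\sum_b\Phi_b(X_b)\ge X_a/2$ is positive definite.

Take first $f(s)=s$. By Lemma \ref{flow} the integral in \eqref{loop} is at
most $(\frac13+o(1))s\ms D_a(s)$. So $\mc E_{n+1}(f)\le\frac12\mc E_n(f)$,
and $|F_{n_0}|_1$ is negligible. Next we claim that
$$
\psi(s)\ms D_a(s)-\sum_b\int_{[g,\,\alpha_{ab}s-2g]}
\vartheta^2\psi(s')\Phi_b(\ms D_b(s'))\,ds'\ge c\sqrt g .
$$
For $g\le s\le\sqrt\ell$ this follows from \eqref{floweq}, since the
interval $[0,g/2]$ is missing from the integral. For $s>\sqrt\ell$ use
$\psi(s')\le\psi(s)(s/s')^{c_0\beta}$, and
$\vartheta-\vartheta^2\ge\beta/2$ on $[0,m(s)]$. By \eqref{Bm} the left hand
side is at least $\beta\psi(s)(c\sqrt s-s^{0.46}-Cc_0\sqrt s)$, which
exceeds $\sqrt g$ if $c_0$ is small. Thus
$\mc E_n(\psi)-\mc E_{n+1}(\psi)\ge c\sqrt g|F_n|_1^2$. Summing over $n$
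proves \eqref{energy}.

Call a slow vector $V$ \emph{nonresonant} if $|V|_{-1}\le\ell^C$ and
$|\Omega|\ge\varepsilon^{-1/2}(\lambda+|\bk|^2)$ on its support. Then
$V'=V/(i\Omega)$ has negligible norm $|V'|_1$. By Lemmas \ref{eff} and
\ref{pair}, $(\lambda-\mc L)\mc WV'=-\Pi V$ up to a negligible error. So
nonresonant errors can be cancelled, and $F'$ will be the sum of the
corresponding vectors $V'$. Write $\simeq$ for equality up to nonresonant
terms and terms whose norm $|\cdot|_{-1}$ is at most $C\Theta(1+|F|_1)$. By
Lemmas \ref{eff} and \ref{contact}(b), it suffices to show that
\begin{equation}\label{goal}
(\lambda-i\Omega-\ms B+\ms B^*)F+\beta R\simeq Q_J^\zeta .
\end{equation}
Since $F$ is a chain, $(\lambda-i\Omega)F\simeq0$.

\emph{Splitting.} Subtracting the terms $Q$ of $\beta R$ from $\ms BF$
multiplies the splittings of the top pair by $\vartheta$. Let a particle $k$
split into $k/2\pm p'$, of scale $s'$. The splittings not included in
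$\ms R$ are of five types.
\begin{itemize}
\item[(i)] The particle is not in the top pair. Then
$|k|\le\varepsilon e^{-s}$, and the contribution is negligible.
\item[(ii)] The direction of $p'$ is not good.
\item[(iii)] $|s'-\alpha_{ab}s|\le2g$.
\item[(iv)] The new modes differ. Then
$|\Omega|\ge c\varepsilon^{1/10}|p'|$ with $|p'|\le\varepsilon$, so this
part is nonresonant.
\item[(v)] The new modes are $(b,b)$, $\alpha_{ab}=1/2$ and $s'>s/2+2g$.
\end{itemize}
Types (ii) and (iii) are $\simeq0$ by the adjoint form of Lemma \ref{pair},
with $\mc A=Cg$. In case (v), $|p'|^2\le2\varepsilon^4|k|$, and the new
frequency is
$$
\Omega=\nabla\omega_b(p')\cdot k-\omega_a(k)+O(\varepsilon|k|).
$$
If $\omega_b$ is linear then $a\neq b$, and
$|\Omega|\ge c\varepsilon^{1/10}|k|$ because the old top pair is good. If
$\omega_b$ is not linear, the derivative of
$\nabla\omega_b(k_\varphi)\cdot k$ in $\varphi$ is
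$(\omega_b+\omega_b'')(\varphi)\,k_{\varphi+\pi/2}\cdot k$, and the first
factor is a nonzero analytic function. So the same lower bound holds outside
a set of directions whose measure is negligible, uniformly in $k$. We add
this set to (ii), and the rest of (v) is nonresonant. Altogether, the
splitting terms in \eqref{goal} are
$\simeq-\vartheta\ms RF\simeq-\Sigma(F-F_2)$.

\emph{Merging.} We have $\ms B^*F_2=0$, since the total momentum vanishes.
Hence $\ms B^*F\simeq\ms B^*\vartheta\Sigma^{-1}\ms RF$, which is given by
\eqref{loop}. Add the remaining terms of $\beta R$. The matrix elements
which change the mode produce a nonresonant vector, as in (iv). By
\eqref{floweq}, the others are those of $\Sigma$, except for the omission of
a set of scales $s'$ of length at most $3g$. Since
$\Phi_b(\ms D_b(s'))=O(1/\sqrt{s'})$, the difference is $O(\sqrt g|k|^2)$.
So the merging terms are $\simeq\Sigma F$.

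The sum is $\Sigma F_2=\tilde Q$. As in (ii) and (iv),
$\tilde Q\simeq Q_J^\zeta$. This proves \eqref{goal}. The last assertion
holds because splitting only decreases the scale of the top pair.
\end{proof}

\section{The fluctuation-dissipation equation}\label{sec6}

Fix $m$ with $\sqrt\ell/200\le m\le\ell/100$. Call a quantity \emph{tiny} if
it is $O(\exp(-cm^{0.05}))$. This property survives multiplication by
$\ell^{Cg}$.

\begin{proposition}\label{FD}
There is a real form $B_m$ satisfying \eqref{Bm} with the following
property. For $|k|\le e^{-50m}$ there is a physical
$\phi^\zeta_{m,k}\in\mf F_k$, measurable in $k$ and of degree at most $m$,
such that $\|\phi^\zeta_{m,k}\|+\|\phi^\zeta_{m,k}\|_{-1}\le e^{3m}$ and
$\|\mc L\phi^\zeta_{m,k}+R^\zeta_{m,k}\|_{-1}$ is tiny.
\end{proposition}

The proof occupies this section. Put
$$
m'=m+m^{0.9},\qquad\nu=e^{-2m'},\qquad N=\lfloor m^{0.55}\rfloor,\qquad
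Q=Q^\zeta_{[g,m]}.
$$
Let $\mc L_N$ be the compression of $\mc L$ to physical vectors of degree at
most $N$. Define
$$
\phi=\phi_k^\zeta=(\nu-\mc L_N)^{-1}\Pi Q\in\mf F_k,\qquad
B_m(\zeta',\zeta)=\ip{\sigma_{\zeta'}}{\phi_0^\zeta}.
$$
By Lemma \ref{contact}(b), $\|\phi\|_{1,\nu}\le\|\Pi Q\|_{-1}\le C\sqrt m$.

\subsection{The form $B_m$}
Let $k=0$, and let $J$ be $[g,m]$ or $[m,m']$. Put $[J]=\int_Js^{-1/2}ds$.
Apply Proposition \ref{ansatz} with $\beta=0$ and $\zeta'$ in place of
$\zeta$, and reflect space. We obtain a physical $f$ of degree at most $g$
with
$$
\|(\nu-\mc L^*)f-\Pi Q_J^{\zeta'}\|_{-1,\nu}^2\le CK[J],\qquad
|\ip f{\Pi Q}|\le C[J].
$$
In the first bound we replaced $\lambda$ by $\nu$, which is allowed because
$\sqrt\nu\|F+F'\|\le C|F+F'|_1$. For the second, the kernel of $F_2$ is
$O(s^{-1/2}|p|^{-2})$, and $F'$, $\Gamma$ and $1-\Pi$ contribute negligible
amounts. Testing the equation for $\phi$ with $f$ gives
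$$
|\ip{Q_J^{\zeta'}}\phi|\le C[J]+C\sqrt{K[J]}\,\|\phi\|_{1,\nu}.
$$
Since $\ip Q\phi=\|\phi\|_{1,\nu}^2$, the choice $J=[g,m]$ yields
$\|\phi\|_{1,\nu}^2\le CK\sqrt m$. For $J=[m,m']$ we have $[J]\le m^{0.4}$,
so the right hand side is $O(Km^{0.45})$. By Lemma \ref{BG},
$\|\sigma_{\zeta'}-\Pi Q^{\zeta'}_{[g,m']}\|_{-1,\nu}\le C\Theta$. Hence
$$
B_m(\zeta',\zeta)=\ip{Q^{\zeta'}_{[g,m]}}{\phi_0^\zeta}+O(Km^{0.45}),
$$
which implies \eqref{Bm}.

Now let $|k|\le e^{-50m}$. For a finite set $B$, let $x(B)$ be the
coordinatewise minimum of its sites. Multiplication by $e^{-ik\cdot x(B)}$
identifies the physical parts of $\mf F_k$ and $\mf F_0$. The nonzero
entries of $\mc L_N$ change $x(B)$ by at most one, and their absolute row
and column sums are $O(N)$. So the identification changes $\mc L_N$ by
$O(N|k|)$. It changes $Q$ by $O(|k|^{1/2})$, because the Fourier transform
of the indicator of an annulus is $O(|z|^{-3/2})$. Therefore
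\begin{equation}\label{cont}
\ip{\sigma_{\zeta'}}{\phi_k^\zeta}=B_m(\zeta',\zeta)+O(N\nu^{-2}|k|^{1/2}),
\end{equation}
and the error is tiny.

\subsection{Cutoff of large degrees}
We use a weight in the degree $\mc N$, as in \cite{LY}. Let
$\tilde\phi=e^{\delta\mc N}\phi$ and test the equation with
$e^{\delta\mc N}\tilde\phi$. Conjugation by $e^{\delta\mc N}$ amounts to
multiplying the contact operators in \eqref{gen} by factors $1+O(\delta)$.
By Lemma \ref{contact}(c), this changes the quadratic form by at most
$C(\delta\sqrt m+\delta^2m)\|\tilde\phi\|_{1,\nu}^2$. With
$\delta=c/\sqrt m$ we get $\|\tilde\phi\|_{1,\nu}\le C\sqrt m$, and so
$|\tilde\phi|_1+\|\tilde\phi^{\rm f}\|\le\ell^C$. The part of $\mc L\phi$ of
degree above $N$ involves only degrees at least $N-2$ of $\phi$. It comes
from terms $T'^*\ms ZT$ in which $T'$ is a contact operator and $T$ is
$\ms d$, $\ms r_q^{(1)}$ or a contact operator. As $e^{-\delta N}$ is tiny,
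\begin{equation}\label{trunc}
|(\nu-\mc L)\phi-\Pi Q|_{-1}\ \text{ is tiny.}
\end{equation}

\subsection{Cutoff of small momenta}
For a list of momenta let $\varkappa$ be the smallest modulus of the sum
over a nonempty proper sublist, with $\varkappa=\infty$ for a list of
length one. Let $P=P_\kappa$ be the projection on $\{\varkappa<\kappa\}$, in
$\mf F_k$ and in $\mf F$. We take $\kappa_0\le\kappa\le e^{-m}/2$, where
$\kappa_0=\exp(-m-m^{0.9}/2)$. In this subsection $u,f\in\mf F_k$ are
physical, of degree at most $N+3$, and $\|u\|_1,\|f\|_1\le\ell^C$. The sign
$\doteq$ means equality up to tiny errors.

Merging two entries of a list cannot decrease $\varkappa$. Moreover:
\begin{equation}\label{discs}
\begin{gathered}
\text{if the merged list has $\varkappa\ge t$, then the original list has
$\varkappa<t$}\\
\text{only for $k_1$ in a union of $O(2^N)$ discs of radius $t$.}
\end{gathered}
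\end{equation}
The centers of the discs are, up to sign, sums of entries of the merged
list. By the Schwarz inequality, $[a_{x,v},P]$ has tiny norm on $\mf F$.
Hence so has $(1-\ms Z)P\ms Z$. A single annihilator from $\mf F_k$ to
$\mf F$ commutes with $P$.

\begin{lemma}\label{comm}
Let $T$ be a product of two annihilators. The vacuum component of $[T,P]u$
is $TPu_2$. The rest is, up to a tiny error, supported on lists with
$\kappa\le\varkappa\le M<\kappa e^N$, and has norm at most
$$
C\sqrt{N\log N}\,\|(P_\kappa-P_{\kappa e^{-N}})\nabla u\| .
$$
For a product $T$ of three or four annihilators, $[T,P]u$ is tiny.
\end{lemma}

\begin{proof}
$[T,P]$ is the restriction of $T$ to $\varkappa<\kappa$ before merging and
$\varkappa\ge\kappa$ after. Except in the vacuum component, this forces
$M\ge\kappa$, and $|\bk|\ge M/2$ before merging. A set of values of $k_1$ of
measure at most $\delta M^2$ contributes at most $CN^2\delta|u|_1^2$ to the
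squared norm. By \eqref{discs}, with $\delta=C2^Ne^{-2N}$, we may discard
the part where $M\ge\kappa e^N$, and the part where
$\varkappa<\kappa e^{-N}$ before merging.

On the remaining set $|k_1|\le CNM$, so Lemma \ref{pair} applies with
$\mc A=C\log N$. There $\lambda\le|\bk|^2$ and all momenta are at most
$e^{-m/2}$. By \eqref{Zd} and \eqref{PS} we may thus replace $\ms du$ by
$\ms Z\ms du$. This proves the bound. A further annihilator has a tiny
commutator with $P$, and is tiny on $[T,P]u$ by \eqref{PS}.
\end{proof}

We now move $P$ to the middle of each term $\ip{T'Pu}{\ms ZTf}$ of
$\ip{Pu}{\mc Lf}$. For $T'\neq\ms s$ this term is
$$
\doteq\ \ip{\ms ZT'u}{P\ms ZTf}+\ip{[T',P]u}{\ms ZTf}.
$$
For $T'=\ms s$, identity \eqref{Zd} gives
$$
\ip{\ms sPu}{\ms Z\ms df}=\ip{\ms sPu}{\ms df}
-\ip{(a_{0,v}^2-a_{e_i,v}^2)Pu}{\ms cf}.
$$
Since $u$ is physical,
$(a_{0,v}^2-a_{e_i,v}^2)Pu=(1-e^{ik_0\cdot e_i})[a_{0,v}^2,P]u$, which is
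tiny by Lemma \ref{comm}. We conclude that
\begin{equation}\label{BC}
\ip{Pu}{\mc Lf}\doteq\mc B(u,f)+\mc C(u,f),
\end{equation}
where
\begin{align*}
\mc B(u,f)&=-\ip{\nabla u}{P\nabla f}+\ip u{PA_0f}
+\sum_{i,v}v_i\sqrt{\chi_v}\big\{\ip{\ms Z\ms du}{P\ms cf}
-\ip{\ms cu}{P\ms Z\ms df}\big\},\\
\mc C(u,f)&=-\sum_{i,v}v_i\sqrt{\chi_v}\,\ip{[\ms c,P]u}{\ms Z\ms df}
-\sum_q\ip{[\ms r_q^{(2)},P]u}{\ms Z\ms r_qf}.
\end{align*}
The operator $A_0$ is antisymmetric and commutes with $P$, so
$\Re\mc B(u,u)=-\|P\nabla u\|^2$. Formula \eqref{BC} also holds for
$\mc L^*$, with the adjoint of $\mc B$ and with a form $\mc C'$ of the same
type as $\mc C$.

For $f=\phi$, the vacuum components give a tiny contribution to $\mc C$.
In the first sum this is because the vacuum component of $\ms d\phi$ is
$O(|k|\,\|\phi\|)$. In the second, the contribution of $u^{\rm f}$ is tiny
by the Schwarz inequality. So by \eqref{Gam} we have
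$\ms r_q^{(2)}Pu_2\doteq-\ms r_q^{(1)}z$ for all $q$, where $z$ is a fast
vector of degree one with $\|z\|\le\ell^C$. Testing the equation for $\phi$
with $z$ gives
$$
\sum_q\ip{\ms r_q^{(1)}z}{\ms Z\ms r_q\phi}
=\ip z{(\mc L^{ex}-\nu)\phi}=O\big((|k|+\nu)\|z\|\,\|\phi\|\big)\doteq0 .
$$

Let $\mc E(\kappa)=\|P_\kappa\nabla\phi\|^2+\nu\|P_\kappa\phi\|^2$. We have
$PQ=0$, and $(1-\Pi)Q$ has a constant Fourier transform of size $O(1)$.
For the estimate of $P\Pi Q$ we treat this constant part separately. The
vector $(1-\Pi)Q$ is a bounded combination of the vectors obtained by
applying $(a_{0,v}^2)^*$ to the vacuum, with coefficients
$O(\varepsilon^2)$. To remove it we use the freedom to modify $Q$ at the
scale $g$. Let $Q^\circ$ be $Q$ minus the multiple of
$Q^\zeta_{[g,g+1]}$ for which the integral over $p$ vanishes. The multiple
is bounded and independent of $k$ and $\zeta$. Then
\begin{equation}\label{Qcirc}
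\Pi Q^\circ=Q^\circ,\qquad PQ^\circ=0,\qquad |Q-Q^\circ|_{-1}\le C .
\end{equation}
\emph{We use $Q^\circ$ in place of $Q^\zeta_{[g,m]}$ in the definition of
$\phi$, and in \eqref{R}.} This affects none of the preceding estimates. In
Proposition \ref{ansatz} it adds splittings with $s'\in[g,g+1]$, which are
$\simeq0$ by Lemma \ref{pair}. In the proof of \eqref{Bm} it adds an error
$O(\|\phi\|_{1,\nu})$. The proofs of \eqref{cont} and \eqref{trunc} are
unchanged. By \eqref{trunc} and \eqref{Qcirc},
\begin{equation}\label{harm}
\ip{Pu}{(\nu-\mc L)\phi}\doteq0 .
\end{equation}

Take $u=f=\phi$ in \eqref{BC} and \eqref{harm}. Lemma \ref{comm} gives, up
to a tiny error,
$$
\mc E(\kappa e^{-N})\le\mc E(\kappa)\le
C\sqrt{N\log N}\,\big[\mc E(\kappa e^N)-\mc E(\kappa e^{-N})\big].
$$
So $\mc E$ is multiplied by at most $1-c(N\log N)^{-1/2}$ whenever $\kappa$
is divided by $e^{2N}$. There is room for $cm^{0.35}$ such steps, and
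$m^{0.35}(N\log N)^{-1/2}\ge m^{0.07}$. Hence $\mc E(\kappa_0e^N)$ is tiny.

Now fix $\kappa=\kappa_0$. By Lemma \ref{comm}, $\mc C(u,\phi)$ is tiny. So
is $\mc C'(\phi,u)$; for its vacuum component use Lemma \ref{pair} and the
bound $|P\phi_2|_1^2\le C\mc E(\kappa)$, which holds up to a tiny error by
\eqref{PS}. Applying \eqref{BC} first for $\mc L^*$ and then for $\mc L$, we
get
$$
\ip u{(\nu-\mc L)\Pi P\phi}\doteq\nu\ip u{P\phi}-\mc B(u,\phi)
\doteq\ip{Pu}{(\nu-\mc L)\phi}\doteq0 .
$$
By Lemma \ref{contact}(a), truncating a test vector at degree $N+3$
increases its norm $\|\cdot\|_1$ at most by a factor $\ell^C$. Therefore
\begin{equation}\label{cut}
\|(\nu-\mc L)\Pi(1-P)\phi-Q^\circ\|_{-1}\ \text{ is tiny.}
\end{equation}

\subsection{Proof of Proposition \ref{FD}}
Let $\phi_E\in E$ be the conserved part of the component of degree one of
$\phi$, and set $\phi^\zeta_{m,k}=\Pi(1-P)\phi-\phi_E$. The component of
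degree one of $(1-P)\phi-\phi_E$ is fast, and the other components have all
their momenta at least $\kappa_0$. By Lemma \ref{contact}(a),
$$
\|\phi^\zeta_{m,k}\|+\|\phi^\zeta_{m,k}\|_{-1}
\le\ell^C\kappa_0^{-1}\nu^{-1/2}\le e^{3m}.
$$
In particular $\nu\|\phi^\zeta_{m,k}\|_{-1}$ is tiny.

For $h\in E$ we have
$\mc L^*h=-i\ms A(k)h-i\sigma_{k\otimes h}+O(|k|^2)$ in $\mf F_k$. Testing
the equation for $\phi$ with $h$ shows first that
$\|\phi_E\|\le C|k|\nu^{-1}\|\phi\|$, so that $\|\mc L\phi_E\|_{-1}$ is
tiny. It then shows that
$$
\nu\phi_E=i\sum_{h\in\mc O}\ip{\sigma_{k\otimes h}}\phi\,h
+O(|k|^2\nu^{-1}\|\phi\|).
$$
In degree one, $\|\cdot\|_{-1}\le C|k|^{-1}\|\cdot\|$. The proposition now
follows from \eqref{cont} and \eqref{cut}. Note that, by \eqref{Qcirc},
$R^\zeta_{m,k}$ is physical. \qed

\section{Proof of the resolvent estimate}\label{sec7}

\begin{lemma}\label{tensor}
Let $m$ be as in Section \ref{sec6}. Let $W\in\mf F$ have degree at most
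$g$ and all momenta at most $e^{-50m}$. Let $\rho_k$ be physical, of degree
at most $m+3$. Then
\begin{equation}\label{t1}
\|\Pi(\rho\star W)\|_{-1}\le\ell^{Cg}\|W\|\sup_k\|\rho_k\|_{-1}.
\end{equation}
If all particles of $W$ are in states of $E$, then
$$
\|\mc L\Pi(\rho\star W)-\Pi((\mc L\rho)\star W)\|_{-1}
\le\ell^{Cg}e^{-50m}\|W\|\sup_k(\|\rho_k\|+\|\rho_k\|_{-1}).
$$
\end{lemma}

\begin{proof}
Let $u$ be physical with $\|u\|_1=1$, and truncate it at degree $\ell$. For
$n\le g$, the vector $u_\bk=a(k_1)\cdots a(k_n)u$ is physical. The operators
$T=\ms d,\ms r_q$ commute with annihilators, so
$$
\int\|\ms ZTu_\bk\|^2d\bk\le\ell^n\|Tu\|^2\le\ell^{n+C}.
$$
Hence $\int\|u_\bk\|_1^2\,d\bk\le\ell^{Cg}$, and \eqref{t1} follows from the
Schwarz inequality.

Call the particles of $W$ spectators, and write $\rho\star W=\ms W\rho$,
where $\ms W$ creates them. Since $\ms Z\ms W=\ms Z\ms W\ms Z$, a term
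$T'^*\ms ZT$ of \eqref{gen} contributes
$$
\ip{\ms ZT'u}{[T,\ms W]\rho}
-\ip{(1-\ms Z)T'u}{(1-\ms Z)\ms W\ms ZT\rho}
$$
to the difference which we have to estimate. Both vectors on the right of
the scalar products have norm at most
$\ell^{Cg}e^{-50m}\|W\|\sup\|\rho_k\|$. Indeed, if a spectator is
annihilated alone, then $\ms d$ gives a factor of the size of its momentum
and $\ms r_q^{(1)}$ gives zero. If it is annihilated with another particle,
or is forced by $1-\ms Z$ to occupy a given point, then its momentum is
integrated out, and the Schwarz inequality gives the same factor as in
\eqref{PS}.

The vectors on the left have norm at most $\ell^C$, except $\ms Z\ms su$.
In that term we may omit $\ms Z$, at a cost of the type just estimated. What
remains is $\ip u{\rho\star A_0W}$. Apply \eqref{t1} and
$\|A_0W\|\le Cge^{-50m}\|W\|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{res}]
Take the forms $B_m$ of Proposition \ref{FD}, whose proof used Section
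\ref{sec5} only with $\beta=0$. Apply Proposition \ref{ansatz} with
$\beta=(\log\ell)^{-7/8}$ and $J=[g,\ell]$, and put
$$
f=\mc W(F+F')+\beta U,\qquad
U=\sum_{m>0}\sum_{i,h}\Pi\big(\phi_m^{e_i\otimes h}\star W_{m,i,h}\big).
$$
We have $\|W_{m,i,h}\|\le C|F|_1\le\ell$. By Proposition \ref{FD} and Lemma
\ref{tensor}, $(\lambda-\mc L)U-\Pi R$ has negligible norm
$\|\cdot\|_{-1}$. By Lemma \ref{BG},
$\|\sigma_\zeta-\Pi Q^\zeta_J\|_{-1}\le C\Theta$. Therefore \eqref{energy}
gives
$$
\|(\lambda-\mc L)f-\sigma_\zeta\|_{-1}^2
\le C\Theta^2+CK\int_0^\ell\psi(s)\frac{ds}{\sqrt s}
\le\sqrt\ell\,\exp\{-c(\log\ell)^{1/8}\}.
$$
The product $\ip{\sigma_\zeta}U$ is negligible, since it involves an
integral over the momentum of a spectator. By Lemmas \ref{eff} and
\ref{flow},
$$
\ip{\sigma_\zeta}f=\sum_b\int_g^\ell\Phi_b(\ms D_b(s))(\zeta,\zeta)\,ds+o(1)
=\sqrt{2\ell}\,\{D_*(\zeta,\zeta)+O(\beta K)\}.
$$
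Finally, by \eqref{dual},
$$
|\mc R_\zeta(\lambda)-\ip{\sigma_\zeta}f|
\le\mc R_\zeta(\lambda)^{1/2}\,\|(\lambda-\mc L)f-\sigma_\zeta\|_{-1}.
$$
Since $\beta K=(\log\ell)^{-1/8}$, the lemma follows.
\end{proof}

\section{The mode coupling equation}\label{sec8}

In this section $[f]$ is the average of $f$ over $\mc V$, $E_0\subset E$ is
the plane of linear functions, and $X(j)=X(j,j)$. By \eqref{nd}, $[j^2]>0$
for every nonzero $j\in\mc J$.

\begin{proposition}\label{fixed}
If $\bl$ is regular, \eqref{MC} has a symmetric positive definite solution.
At any such solution $1+\mc P$ is invertible.
\end{proposition}

\begin{proof}
Add $\epsilon$ times the identity to the right hand side of the equation for
$X_a$. The resulting map preserves the convex set
$\{\epsilon\le X_a\le C/\epsilon\}$, so it has a fixed point by Brouwer's
theorem. The forms $X_a$ are comparable within a factor $\sqrt2$. Let $M$
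now denote the largest of their eigenvalues. For $\bl=0$, formula \eqref{G}
shows that $G_j(h,h')$ is a nonzero multiple of $[jhh']$, so that
$j\mapsto G_j$ is injective. This fact, or (R1), gives $X_a\ge c/M$. For
existence it is thus enough to exclude that $M\to\infty$ along a sequence
$\epsilon\to0$. We pass to subsequences freely.

\emph{Three modes.} Let $x_b(\varphi)=k_\varphi h_b(\varphi)$. Then
$$
\Phi_b(X)(j)=\frac1{2\pi^2}\int_0^\pi
\frac{G_j(h_b,h_b)^2}{X(x_b)}\,d\varphi .
$$
Let $M_b$ be the norm of $X_b$ on the span of the $x_b(\varphi)$. By (R2),
$M_b\ge c/M_b$, so $M_b\ge c$. Hence
$X_b(x_b)\ge c\{M^{-1}+(y_b\cdot x_b)^2\}$ for some unit vector $y_b$ in
this span, and
$$
1\le\frac\epsilon M+C\sum_b\int_0^\pi
\frac{d\varphi}{1+M(y_b\cdot x_b(\varphi))^2}.
$$
If $y_b$ converges, the limit of $y_b\cdot x_b(\varphi)$ is a nonzero
analytic function. So the right hand side tends to zero, a contradiction.

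Suppose that $\mc PY=-Y$ with $Y$ real, and put
$f_b(\varphi)=Y_b(x_b)/X_b(x_b)$. By \eqref{P} and $\mc PX=X$, the number
$-f_a(\varphi)$ is an average of the values $f_b(\varphi')$, with weights
comparable to $G_{x_a(\varphi)}(h_b(\varphi'),h_b(\varphi'))^2$. For each
$b$ these weights vanish identically or are positive almost everywhere.
Taking a point where $|f|$ is maximal, we find that some $f_b$ is constant
and of maximal modulus. Taking next the point of this mode given by (R2), we
find $f_b=-f_b$. So all $f_b$ vanish, and $Y=-\mc PY=0$.

\emph{The case $\bl=0$: existence.} Let $\mc Y\ne\mc J$ be the kernel of
$\lim X/M$. Let $\mc Z\subset\mc Y$ be the space of limits of sequences $j$
along which $MX(j)$ is bounded. It is spanned by the limits of the
eigenvectors whose eigenvalues are $O(1/M)$. Put
$Y_k=\{h:kh\in\mc Y\}$ and $Z_k=\{h:kh\in\mc Z\}$. We need two facts.

(1) \emph{For almost every $k$, $[jh^2]=0$ for all $j\in\mc Z$ and
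$h\in Y_k$.} Indeed $\tr[G_jH_j]\ge G_j(h,h)^2/(2X(k_\varphi h))$ for unit
vectors $h$, by the variational formula for an inverse. Multiply by $M$ and
use Fatou's lemma. It follows that the span $\mc U$ of the products $hh'$,
with $h,h'\in Y_k$ for one such $k$, satisfies $\mc U\cap\mc Z=\{0\}$.

(2) \emph{If $[jh^2]=0$ for $h\in Z_k$ and almost every $k$, then
$j\in\mc Y$.} Indeed $H_j/M$ is bounded, and
$2\tr[H_j\ms NH_j]=\tr[G_jH_j]\le CM$. So every limit point of $H_j/M$ is a
symmetric operator with range in $Z_{k_\varphi}$, and $X(j)/M\to0$ by
dominated convergence.

Outside finitely many directions, $Z_k$ has constant dimension and depends
analytically on $k$. This dimension is positive, by (2) and
$\mc Y\neq\mc J$. Since a nonzero polynomial has finitely many linear
factors, $\dim\mc Z\ge2$. There are three cases.

Suppose that $Z_k$ is a fixed line $\bb Rh$, so that $hE_0\subset\mc Z$. By
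(2), $Y_k$ contains $\{h':[kh'h^2]=0\}$, which is a plane not containing
$k$. These planes are not almost all equal, since otherwise some nonzero
$k'\in E_0$ would satisfy $[kk'h^2]=0$ for all $k$, including $k=k'$. So
they span $E$. As $h\in Y_k$, we get $hE_0\subset hE\subset\mc U$,
contradicting (1).

Otherwise there is, on some arc, an analytic choice of nonzero
$h_k\in Z_k$ whose values span a space $E'$ of dimension two or three. If
$\dim E'=3$, we can choose five values of $h_k$ any three of which are
independent. Their squares are independent, so $\dim\mc U\ge5$. Polynomials
of degree at most two form a space of dimension six, so again (1) is
contradicted.

If $\dim E'=2$, then $\mc U$ contains all products of two elements of $E'$.
For $E'=E_0$ this gives $kh_k\in\mc U\cap\mc Z$. For $E'\ne E_0$,
multiplication is injective on the four dimensional space $E_0\otimes E'$.
Its image contains the plane $(E_0\cap E')E'\subset\mc U$. It also contains
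three independent elements $kh_k$ of $\mc Z$, obtained by taking both
factors pairwise nonparallel. This contradicts (1) and proves existence.

\emph{The case $\bl=0$: invertibility.} $\mc P$ commutes with
transposition. So if $-1$ is an eigenvalue, there is a Hermitian form $Y$ on
the complexification of $\mc J$ with $\mc PY=-Y$, such that $X\pm Y\ge0$ and
one of these two forms has a kernel. Since $\mc P(X\pm Y)=X\mp Y$, formula
\eqref{P} shows that all maps $j\mapsto k_\varphi H_jh$ send each of the two
kernels into the other. As $j\mapsto H_j$ is injective, both kernels have
dimension at least two. Their intersection is trivial and $\dim\mc J=5$, so
one of them has dimension exactly two. For each $\varphi$ the other contains
a $j$ for which $H_j$ has rank at least two, because the sum of two
independent symmetric matrices of rank one has rank two. Hence all elements
of the two dimensional kernel are divisible by $k_\varphi$, for every
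$\varphi$. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
Let $\bl\ne0$ be constant and write $\theta,\chi$ for $\theta_v,\chi_v$. By
\eqref{G}, $G_j(h,h')$ is a positive multiple of $[\tilde\jmath\,hh']$, where
$$
\tilde\jmath=(1-6\chi)(j-\Pi_Ej)-2\chi\,\Pi_Ej .
$$
Normalize $k\in E_0$ by $[k^2]=1$, and let $k'\in E_0$ satisfy $[kk']=0$ and
$[k'^2]=1$. Odd polynomials have average zero. So $\ms A(k)$ has the
eigenvectors $k'$ and $1\pm k$, with eigenvalues $0$ and $\pm(1-2\theta)$.

(b) Let $\chi\ne1/6$. As $k$ varies, the squares $k'^2$ span the homogeneous
quadratic polynomials. For each sign, the span of the squares $(1\pm k)^2$
contains $E_0$. All these squares together span the polynomials of degree at
most two. Since $[\tilde\jmath^{\,2}]>0$ for $j\ne0$, (R1) holds. For
$j=kk'$ we have $[\tilde\jmath\,j]=(1-6\chi)[j^2]\ne0$, and for
$j=k(1\pm k)$ we have $[\tilde\jmath\,k]=-2\chi\neq0$. This gives (R2).

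(a) Let $d(\bl)$ be the discriminant of the characteristic polynomial of
$\ms A(e_1)$. Where $d\neq0$ there are three modes. There (R1) is equivalent
to the injectivity of the linear map which sends $j$ to the coefficients of
the polynomials $\tr[G_j\ms A(k)^n]$, $n=0,1,2$. Its Gram determinant is
analytic in $\bl$, and not identically zero by (b).

Next put $f_b(\varphi)=G_{e_1h_b(0)}(h_b(\varphi),h_b(\varphi))$. Condition
(R2) holds if $\prod_b\{f_b(0)^2+f_b'(0)^2\}\ne0$. Each factor is a
polynomial in $\pi_b(0)$ and $\pi_b'(0)$. After multiplication by a power of
$d$, the product is therefore a symmetric polynomial in the eigenvalues with
analytic coefficients, and so it is analytic on all of $E$. We check that it
is nonzero for constant $\bl$ with $1/6<\chi<1/4$. For the mode $k'$,
$f_b'(0)$ is a nonzero multiple of $(1-6\chi)[k^2k'^2]$. For the modes
$1\pm k$, $f_b(0)$ is a nonzero multiple of
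$(1-6\chi)([k^4]-1)-8\chi$, which is negative.

(c) If $\chi=1/6$ and $j=kh$ with $h$ linear, then
$\tilde\jmath=-\frac13[kh]$. If $[kh]=0$, then $G_\zeta=0$. Lemma \ref{BG}
and \eqref{dual} give $\mc R_\zeta(\lambda)\le C\Theta^2$.

If $[kh]\neq0$, then $G_\zeta$ is a nonzero multiple of the identity. Let
$h_p$ be a unit vector in the kernel of $\ms A(p)$. Let $F\in\mf F_0$ have
degree two and kernel $|p|^{-2}h_p\otimes h_p$ on $g\le s(p)\le\ell$. Then
$\Omega F=0$ and $\ms B^*F=0$, and also $\ms BF=0$ because $G_{ph_p}=0$.
Since $|F|_1^2\le C\ell$, Lemma \ref{eff} and \eqref{dual} give
$$
c\,\ell\le|\ip{\sigma_\zeta}{\mc WF}|
\le C\,\mc R_\zeta(\lambda)^{1/2}\,\Theta\sqrt\ell .
$$
This is the lower bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} B. J. Alder, T. E. Wainwright: Decay of the velocity
autocorrelation function. Phys. Rev. A {\bf 1}, 18--21 (1970).

\bibitem{An} A. F. Andreev: The hydrodynamics of two- and one-dimensional
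liquids. Sov. Phys. JETP {\bf 51}, 1038 (1980).

\bibitem{ABK} S. Armstrong, A. Bou-Rabee, T. Kuusi: Superdiffusive central
limit theorem for a Brownian particle in a critically-correlated
incompressible random drift. arXiv:2404.01115.

\bibitem{CET} G. Cannizzaro, D. Erhard, F. Toninelli: The stationary AKPZ
equation: logarithmic superdiffusivity. Comm. Pure Appl. Math. {\bf 76}
(2023).

\bibitem{CGT} G. Cannizzaro, M. Gubinelli, F. Toninelli: Gaussian
fluctuations for the stochastic Burgers equation in dimension $d\ge2$.
Comm. Math. Phys. {\bf 405} (2024).

\bibitem{CHT} G. Cannizzaro, L. Haunschmid-Sibitz, F. Toninelli:
$\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the
2D GFF. Ann. Probab. {\bf 50} (2022).

\bibitem{CMT} G. Cannizzaro, Q. Moulard, F. Toninelli: Superdiffusive
central limit theorem for the stochastic Burgers equation at the critical
dimension. arXiv:2501.00344.

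\bibitem{CMOW} G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang: The Gaussian
free-field as a stream function: asymptotics of effective diffusivity in
infra-red cut-off. Ann. Probab. {\bf 53} (2025).

\bibitem{EMY} R. Esposito, R. Marra, H.-T. Yau: Navier-Stokes equations for
stochastic particle systems on the lattice. Comm. Math. Phys. {\bf 182},
395--456 (1996).

\bibitem{FNS} D. Forster, D. Nelson, M. Stephen: Large-distance and
long-time properties of a randomly stirred fluid. Phys. Rev. A {\bf 16},
732--749 (1977).

\bibitem{GJ} P. Gon\c calves, M. Jara: Nonlinear fluctuations of weakly
asymmetric interacting particle systems. Arch. Ration. Mech. Anal.
{\bf 212}, 597--644 (2014).

\bibitem{GLS} G. Gripenberg, S.-O. Londen, O. Staffans: {\it Volterra
Integral and Functional Equations}. Cambridge University Press (1990).

\bibitem{K} T. Kato: {\it Perturbation Theory for Linear Operators}.
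Springer (1966).

\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau:
Superdiffusivity of asymmetric exclusion process in dimensions one and two.
Comm. Math. Phys. {\bf 244}, 455--481 (2004).

\bibitem{LRY} C. Landim, J. A. Ram\'{\i}rez, H.-T. Yau: Superdiffusivity of
two dimensional lattice gas models. arXiv:math/0505090.

\bibitem{LY} C. Landim, H.-T. Yau: Fluctuation-dissipation equation of
asymmetric simple exclusion processes. Probab. Theory Related Fields
{\bf 108}, 321--356 (1997).

\bibitem{M} Q. Moulard: Superdiffusive invariance principle for the
two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.

\bibitem{WAG} T. E. Wainwright, B. J. Alder, D. M. Gass: Decay of time
correlations in two dimensions. Phys. Rev. A {\bf 4}, 233--237 (1971).

\bibitem{W} K.-O. Widman: H\"older continuity of solutions of elliptic
systems. Manuscripta Math. {\bf 5}, 299--308 (1971).

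\bibitem{Y} H.-T. Yau: $(\log t)^{2/3}$ law of the two dimensional
asymmetric simple exclusion process. Ann. of Math. {\bf 159}, 377--405
(2004).

\end{thebibliography}
\end{document}
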